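\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\vare}{\varepsilon}
\newcommand{\T}{\top}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\dtv}{d_{\rm TV}}
\newcommand{\ri}{{\rm i}}

\begin{document}

\title[Gaussian reduction of heteroscedastic time series]
{Gaussian reduction and efficient change point detection in heteroscedastic time series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Change point procedures are usually designed for independent normal observations with known variances, and are then extended to time series one at a time. This paper shows that the extension can be made for all procedures at once. We construct a randomized transformation which turns blocks of $\ell$ consecutive observations into variables that are jointly close, in total variation, to independent normal variables with observed variances. Their expectations are the block means of the signal, and their variances are asymptotically those of the block averages of the data. The transformation does not use the distribution of the errors, which may be dependent and nonstationary, with variances of arbitrary form. If the errors have $p$ moments and their dependence decays with exponent $\nu$, the reduction is possible for $\ell$ above $N^{1/\min(p-1,2\nu)}$, up to logarithms. Below this length no such transformation exists. As a consequence, Gaussian tests and confidence sets become valid for heteroscedastic time series, and one attains the local power of an oracle who has normal data and knows the variances.
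\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
Let the observations follow the model
\[
X_i=\mu_i+u_i,\quad 1\le i\le N,
\]
where $Eu_i=0$. Change point analysis asks whether
\[
H_0:\;\;\mu_1=\mu_2=\ldots=\mu_N
\]
holds and, if not, how many changes there are and where they lie. For independent normal errors with known variance there is a rich theory of exact and optimal procedures, see Cs\"org\H{o} and Horv\'ath (1997), D\"umbgen and Spokoiny (2001), Frick et al.\ (2014), Jewell et al.\ (2022) and Verzelen et al.\ (2023). G\'orecki et al.\ (2018) consider dependent errors of the form $u_i=a(i/N)e_i$. They find the limit of the CUSUM process, which depends on $a$, and estimate the critical values of two of its functionals. Zhou (2013) and Horv\'ath et al.\ (2025) calibrate related statistics, K\"ohne and Mies (2025) treat a multiscale statistic under sub--Gaussian tails, and Heinrichs and Mies (2026) obtain a self--normalized test with a pivotal calibration. Each of these papers deals with particular statistics. Two general questions lie behind them. Which Gaussian procedures can be made valid when the errors are dependent, heteroscedastic and of unknown distribution? How much power must be lost? We show that, above a critical time resolution, all of them can, and that asymptotically nothing is lost. We also determine the critical resolution.

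Two general tools have been available. Strong approximations for nonstationary sequences are given by Mies and Steland (2023) and, with the optimal error $N^{1/p}$, by Bonnerjee et al.\ (2024). The approximating process is not observed, and only functionals that are stable in the supremum norm can be transferred. The error is small relative to a sum of $\ell$ observations only if $\ell\gg N^{2/p}$. The theory of asymptotic equivalence (Brown and Low (1996)) works in total variation and transfers every procedure. The results of this kind known to us assume a known error distribution (Grama and Nussbaum (2002)), normal errors (Carter (2007)), or independent errors with a common symmetric density (Cai and Zhou (2009)). Our reduction is in total variation and is computed from the data. It needs no density, symmetry or stationarity, and under sufficiently weak dependence it reaches the shorter scale $N^{1/(p-1)}$.

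The construction rests on a random signed density whose expectation is exactly normal, whatever the distribution of the summands. It combines two known ideas. Lou et al.\ (2024) obtain reductions between known location models from signed kernels defined by differential operators. Products of a Poisson number of factors are used by Wagner (1987) and Beskos et al.\ (2006) to estimate exponentials without bias. The new step is to show that such a product of operators remains almost positive when the normal variance only slightly exceeds that of the sum. The use of a pilot sample to fix the variance goes back to Stein (1945), and weighting by estimated inverse variances is classical, see e.g.\ Xu and Phillips (2008).

Section~\ref{s:alr} contains the assumptions, the main theorems and their consequences for change point problems. The transformation is described in Section~\ref{s:comp}. All proofs are given in Section~\ref{s:proofs}.

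\section{Assumptions and limit results}\label{s:alr}
The observations take values in $\R^d$, with $d$ fixed, and the errors may depend on $N$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_s$ for the $L^s$ norm, and $\dtv$ for the total variation distance between distributions. Let $\xi_k$, $-\infty<k<\infty$, be independent random elements, and put $\cF_{i,k}=\sigma(\xi_{i-k},\ldots,\xi_{i+k})$.

\begin{assumption}\label{as-1}
There are $p>2$, $\nu>1/2$ and $M>0$ such that for all $i$ and all $k\ge0$,
\[
Eu_i=0,\qquad \|u_i\|_p\le M,\qquad \|u_i-E(u_i|\cF_{i,k})\|_p\le M(k+1)^{-\nu}.
\]
\end{assumption}

This is near epoch dependence. The distribution of $u_i$ may change at every step, and its variance need not be smooth or bounded away from zero. The errors for which G\'orecki et al.\ (2018) justify their tests in the correlated case satisfy Assumption~\ref{as-1} with $p=4$ and $\nu>2$. We also consider light tails and geometric dependence:

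\begin{assumption}\label{as-2}
There are $M>0$ and $0<\rho<1$ such that for all $i$, $s\ge2$ and $k\ge0$,
\[
Eu_i=0,\qquad \|u_i\|_s\le Ms,\qquad \|u_i-E(u_i|\cF_{i,k})\|_2\le M\rho^k.
\]
\end{assumption}

We divide the sample into consecutive blocks $B_1,\ldots,B_m$ of length $\ell$. We assume that $N=m\ell$; otherwise fewer than $\ell$ observations are dropped. Set
\[
\bar\mu_j=\frac1\ell\sum_{i\in B_j}\mu_i,\qquad
\Sigma_j=\frac1\ell\,{\rm Cov}\Big(\sum_{i\in B_j}u_i\Big),\qquad
\Delta^2(\mu)=\sum_{j=1}^m\sum_{i\in B_j}|\mu_i-\bar\mu_j|^2 .
\]
Thus $\Sigma_j$ is the local long--run variance. Let $Q$ be a distribution on $m$--tuples of positive definite matrices. We denote by $\cG(\mu,Q)$ the distribution of $(Y,V)=(Y_j,V_j)_{j\le m}$ when $V$ has distribution $Q$ and
\begin{equation}\label{e:G}
\mbox{given $V$, the $Y_j$ are independent and }\;Y_j\sim\cN(\bar\mu_j,V_j/\ell).
\end{equation}
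Since $V$ is observed, \eqref{e:G} is the normal model with known variances. Throughout,
\[
q=\min(p-1,2\nu)>1,\qquad \vare=(\log N)^{-\gamma},
\]
where $\gamma\ge1$ is an arbitrary fixed number.

Section~\ref{s:comp} defines a randomized transformation $(X_1,\ldots,X_N)\mapsto(Y,V)$. It depends only on $N$, $\ell$, $d$ and $\gamma$, and it computes $(Y_j,V_j)$ from the $j$th block alone. Our main result describes its output.

\begin{theorem}\label{th-main}
(i) Suppose that Assumption~\ref{as-1} holds, $\ell^q\ge N$ and $N\ge N_0$. Then there is a distribution $Q$, not depending on $\mu$ and concentrated on the set
\begin{equation}\label{e:V}
\max_{1\le j\le m}\|V_j-\Sigma_j\|\le C\vare^{1/2},
\end{equation}
such that for every $\mu=(\mu_1,\ldots,\mu_N)$,
\begin{equation}\label{e:main}
\dtv\big((Y,V),\cG(\mu,Q)\big)\le(\log N)^C\Big(\frac N{\ell^q}\Big)^{1/2}+\frac CN+\frac{\Delta(\mu)}{\vare}.
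\end{equation}
(ii) If Assumption~\ref{as-2} holds, $\ell\ge\vare^{-30d-4}$ and $N\ge N_0$, then the same is true without the first term on the right of \eqref{e:main}.

The constants $C$ and $N_0$ depend only on $d$, $\gamma$ and the constants in the assumption.
\end{theorem}

Any test, estimator or confidence set designed for model \eqref{e:G} can therefore be applied to $(Y,V)$. Its error probabilities differ from the Gaussian ones by at most the right side of \eqref{e:main}, uniformly over the errors. No continuity of the procedure is required. By \eqref{e:V}, the $Y_j$ are asymptotically as precise as the block averages of the data. In the setting of G\'orecki et al.\ (2018) we have $q=3$, so blocks slightly longer than $N^{1/3}$ suffice, whereas strong approximation needs $\ell\gg N^{1/2}$. Under Assumption~\ref{as-2}, a power of $\log N$ is enough.

The last term in \eqref{e:main} vanishes under $H_0$. A jump of size $\delta$ gives $\Delta^2(\mu)\le\ell\delta^2/4$, so jumps of size $o(\vare\ell^{-1/2})$ are harmless. A larger jump affects only its own block. Indeed, blocks are processed separately, so for any set $J$ of blocks \eqref{e:main} holds for the marginal distributions of $(Y_j,V_j)_{j\in J}$, with the sum defining $\Delta^2(\mu)$ restricted to $j\in J$.

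The next theorem shows that the length $N^{1/q}$ is critical. It applies to all transformations, including those that combine blocks, and it allows the variances to be inflated by any constant factor.

\begin{theorem}\label{th-low}
Let $d=1$, fix $p,\nu,M$ and $C_0>0$, and suppose that $N/\ell^q\to\infty$. Then for every sequence of randomized transformations $(X_1,\ldots,X_N)\mapsto(Y,V)$,
\[
\liminf_{N\to\infty}\;\sup\;\inf_Q\;\dtv\big((Y,V),\cG(\mu,Q)\big)\ge\frac12 .
\]
The supremum is over all errors satisfying Assumption~\ref{as-1} and all $\mu$ with $\Delta(\mu)=0$. The infimum is over all distributions on $(0,C_0]^m$.
\end{theorem}

In the rest of this section the block length is above the critical one:

\begin{assumption}\label{as-3}
$N^{1/q+\kappa}\le\ell\le N^{1-\kappa}$ with some $\kappa>0$.
\end{assumption}

\subsection{Change point in the mean}\label{ss:cm}~\\
Let $d=1$. Heteroscedasticity can now be removed by a change of time. Define
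\[
t_j=\ell\sum_{k=1}^j\frac1{V_k},\qquad T=t_m,\qquad S(t_j)=\ell\sum_{k=1}^j\frac{Y_k}{V_k},\qquad 0\le j\le m,
\]
and join the values $S(t_j)$ by independent Brownian bridges. Under \eqref{e:G}, the $j$th increment of $S$ has mean $\bar\mu_j(t_j-t_{j-1})$ and variance $t_j-t_{j-1}$. Hence, given $V$,
\begin{equation}\label{e:wn}
S(t)=\int_0^t\tilde\mu(x)dx+W(t),\quad 0\le t\le T,
\end{equation}
where $W$ is a Wiener process and $\tilde\mu=\bar\mu_j$ on $(t_{j-1},t_j]$. This is the homoscedastic white noise model, with the same sequence of levels and a known time scale. Its CUSUM process is
\[
\widehat Z_N(x)=T^{-1/2}\big(S(xT)-xS(T)\big),\quad 0\le x\le1 .
\]
We denote by $B$ a standard Brownian bridge. Theorem~\ref{th-main} and \eqref{e:wn} immediately give the following result.

\begin{corollary}\label{cor-null}
If $H_0$ and Assumptions~\ref{as-1} and~\ref{as-3} hold, then $\dtv(\widehat Z_N,B)\to0$, uniformly over the errors.
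\end{corollary}

Thus the Cram\'er--von Mises, Anderson--Darling, Darling--Erd\H{o}s and multiscale statistics of $\widehat Z_N$ all have their Brownian bridge critical values, even if they depend on $N$. No eigenvalues have to be estimated and no bootstrap is needed.

To describe the power, we use the model of G\'orecki et al.\ (2018).

\begin{assumption}\label{as-4}
$u_i=a(i/N)e_i$, where $a$ has bounded variation on $[0,1]$ and $\inf|a|>0$. The sequence $\{e_i\}$ is stationary, satisfies Assumption~\ref{as-1}, and ${\rm Var}(e_1+\ldots+e_k)/k\to\sigma^2>0$.
\end{assumption}
Put
\[
\mathcal J=\int_0^1\frac{dx}{\sigma^2a^2(x)},\qquad \Lambda(t)=\frac1{\mathcal J}\int_0^t\frac{dx}{\sigma^2a^2(x)} .
\]

\begin{theorem}\label{th-pow}
Suppose that Assumptions~\ref{as-3} and~\ref{as-4} hold.\\
(i) If $\mu_i=\mu_0+N^{-1/2}h(i/N)$, where $h$ has bounded variation, then $\dtv(\widehat Z_N,B+D)\to0$ with
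\[
D(x)=\mathcal J^{1/2}\Big(\int_0^xh(\Lambda^{-1}(y))dy-x\int_0^1h(\Lambda^{-1}(y))dy\Big).
\]
(ii) Let $0=\theta_0<\ldots<\theta_{k_1}=1$ be fixed, and $\mu_i=\mu^{(k)}_N$ for $N\theta_{k-1}<i\le N\theta_k$. If $N^{1/2}\max_{k,k'}|\mu_N^{(k)}-\mu_N^{(k')}|\to\infty$, then $\int_0^1\widehat Z_N^2(x)dx\stackrel{P}{\to}\infty$.
\end{theorem}

Consider an oracle who has independent normal errors with the known variances $\sigma^2a^2(i/N)$. The oracle can form the same process with $\ell=1$, $Y_i=X_i$ and $V_i=\sigma^2a^2(i/N)$, and every translation invariant test is a function of that process. The proof of part (i) shows that it too converges to $B+D$ in total variation. So every such oracle test is matched, in size and in local power, by the same function of $\widehat Z_N$. Note that
\[
\int_0^1(D'(x))^2dx=\min_c\int_0^1\frac{(h(t)-c)^2}{\sigma^2a^2(t)}\,dt,
\]
which is the Fisher information of the oracle.

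\begin{example}
Let $\sigma=1$ and suppose that the mean changes at time $\lfloor N\theta\rfloor$. An unweighted CUSUM compares the two sample means, whose difference has asymptotic variance $1/N$ times
\[
\theta^{-2}\int_0^\theta a^2+(1-\theta)^{-2}\int_\theta^1a^2 .
\]
For $\widehat Z_N$ the corresponding factor is $(\int_0^\theta a^{-2})^{-1}+(\int_\theta^1a^{-2})^{-1}$. It is never larger, by the Cauchy--Schwarz inequality, and the ratio can be arbitrarily small.
\end{example}

\subsection{Other decision problems}\label{ss:dp}~\\
The comparison with the oracle extends to any dimension, to arbitrary variance profiles, and to any problem concerning the mean, such as finding the number or the times of the changes. Let $\Theta_N$ be a set of mean sequences with $\sup_{\Theta_N}\Delta(\mu)=o(\vare)$, and let $L_N(\mu,\cdot)$ be a loss with values in $[0,1]$. For $v=(v_1,\ldots,v_m)$, denote by $\cR_N(v)$ the minimax risk over $\Theta_N$ based on independent $\cN(\bar\mu_j,v_j/\ell)$ observations, with $v$ known. Put $\Sigma=(\Sigma_1,\ldots,\Sigma_m)$.

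\begin{theorem}\label{th-or}
Let Assumption~\ref{as-3} hold and fix $c>0$. There are rules $\hat\delta_N$, not depending on the distribution of the errors, such that
\[
\sup_{\mu\in\Theta_N}EL_N(\mu,\hat\delta_N)\le\cR_N\big((1+C\vare^{1/2})\Sigma\big)+o(1),
\]
uniformly over errors that satisfy Assumption~\ref{as-1} and have $\Sigma_j\ge cI$ for all $j$. Conversely, if the errors are independent and $\cN(0,\Sigma_j)$ in $B_j$, with $\Sigma_j\ge cI$, then every rule has maximal risk at least $\cR_N(\Sigma)-o(1)$, even if it uses $\Sigma$.
\end{theorem}

Unknown heteroscedasticity, dependence and nonnormality together thus cost no more than a vanishing fraction of the sample. The benchmark is the Gaussian oracle; one who knows a particular nonnormal distribution may do better.

\section{Computation of the Gaussian sample}\label{s:comp}
Normal approximation of the block averages is not sufficient for Theorem~\ref{th-main}. Their skewness is typically of order $\ell^{-1/2}$, and this is visible in $N/\ell$ blocks once $\ell=o(N^{1/2})$. We remove all deviations from normality simultaneously, without estimating them.

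\subsection{The case of bounded independent summands}\label{ss:ind}~\\
Let $\varphi$ be the standard normal density on $\R^d$. For $z_1,\ldots,z_k\in\R^d$ define
\begin{equation}\label{e:f}
f(y)=f(y;z_1,\ldots,z_k)=\prod_{r=1}^k(1-z_r^\T\nabla)\,\varphi(y).
\end{equation}
This is a polynomial times $\varphi$, and it integrates to one. We denote by $\cK(z_1,\ldots,z_k)$ the distribution with density $f^+/\int f^+$. For small $z_r$, the function $f$ resembles the normal density with mean $\sum z_r$ and covariance $I-\sum z_rz_r^\T$. Unlike that density, $f$ is affine in each $z_r$, so its expectation involves only the means of the summands.

\begin{theorem}\label{th-ker}
There are constants $c_d,C_d>0$ with the following property. Let $0<\delta\le1/2$ and $0<\eta\le c_d\delta^{d+1}$. Let $z_1,z_2,\ldots$ be independent random vectors with a common mean $\bar z$ and $|z_r|\le\eta$. Let $\Pi$ be independent of them and Poisson with mean $\lambda$. If $\tau$ is drawn from $\cK(z_1,\ldots,z_\Pi)$, then
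\[
\dtv\big(\tau,\cN(\lambda\bar z,I)\big)\le P\Big\{\Big\|\sum_{r=1}^\Pi z_rz_r^\T\Big\|>1-\delta\Big\}+C_d\delta^{-d/2}\exp(-c_d\delta^4/\eta^2).
\]
\end{theorem}

The error is exponentially small, although the distributions of the $z_r$ are unknown and may all be different.

\subsection{The case of dependent heteroscedastic errors}\label{ss:dep}~\\
Set
\[
n=\lceil\vare^{-30d}\rceil,\qquad k_0=\lfloor n^{1/3}\rfloor,\qquad R=n^{1/5},\qquad\lambda=(1-3\vare)n,
\]
\[
b_0=\lfloor\ell/n\rfloor,\qquad g=\lceil\vare b_0\rceil,\qquad b=b_0-2g .
\]
These values are chosen to keep the proofs short, and we make no claim about samples of moderate size. Let $\psi:\R^d\to\R^d$ truncate every coordinate to $[-R,R]$. In each block we carry out the following steps, with independent randomization. The index $j$ of the block is suppressed.

{\bf Cells.} Split the first $nb_0$ indices of the block into $n$ consecutive cells of length $b_0$. Let $I_r$ be the $r$th cell without its first and last $g$ indices. With independent standard normal vectors $G_r$, put
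\[
U_r=b^{-1/2}\sum_{i\in I_r}X_i+\vare G_r,\quad 1\le r\le n.
\]

{\bf Center.} Divide $U_1,\ldots,U_{k_0^2}$ into $k_0$ groups of size $k_0$. Let $\hat c$ be the coordinatewise median of the group averages. Put $\psi_r=\psi(U_r-\hat c)$ for $r>k_0^2$.

{\bf Scale.} Mark each $r>k_0^2$ independently with probability $\vare$, and set
\[
\widehat\Omega=\frac1{\vare n}\sum_{r\ \rm marked}\psi_r\psi_r^\T+\vare^{1/2}I .
\]

{\bf Draw.} Let $n'$ be the number of unmarked $r>k_0^2$. Let $z_1,\ldots,z_{n'}$ be the corresponding vectors $(\lambda\widehat\Omega)^{-1/2}\psi_r$. Draw $\Pi$ from the Poisson distribution with mean $\lambda$, and then $\tau$ from $\cK(z_1,\ldots,z_{\min(\Pi,n')})$.

{\bf Output.} Return
\begin{equation}\label{e:out}
Y=b^{-1/2}\big(\hat c+(\widehat\Omega/\lambda)^{1/2}\tau\big),\qquad V=\frac{\ell}{\lambda b}\,\widehat\Omega .
\end{equation}

\section{Proofs of the asymptotic results}\label{s:proofs}
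The letters $c$ and $C$ denote positive constants whose values may change from line to line.

\subsection{Proofs of the results of Section~\ref{s:comp}}~\\

\begin{lemma}\label{lem-pos}
Let $0<\delta\le1/2$. Suppose that $\sum_rz_rz_r^\T\le(1-\delta)I$ and $\max_r|z_r|\le\eta\le c_d\delta^{d+1}$, with $c_d$ sufficiently small. Then the negative part of the function \eqref{e:f} satisfies
\[
\int f^-(y)dy\le C_d\delta^{-d/2}\exp\big(-\delta^4/(256\eta^2)\big).
\]
\end{lemma}

\begin{proof}
Integration by parts gives, for complex $w$,
\[
K(w)=\int e^{w^\T y}f(y)dy=e^{w^\T w/2}\prod_r(1+w^\T z_r).
\]
Let $a\in\R^d$ with $|a|\le a_0=\delta/(4\eta)$, and put $z_r(a)=z_r/(1+a^\T z_r)$. Since $1+a^\T z_r\ge1-\delta/4$, we have $K(a)>0$ and
\begin{equation}\label{e:za}
|z_r(a)|\le2\eta,\qquad\sum_rz_r(a)z_r(a)^\T\le(1-\delta/2)I.
\end{equation}
Set $F(a)=\nabla\log K(a)=a+\sum_rz_r(a)$. We have
\[
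K(a+\ri\omega)=K(a)e^{\ri a^\T\omega-|\omega|^2/2}\prod_r\big(1+\ri\omega^\T z_r(a)\big).
\]
Fourier inversion of $e^{a^\T y}f(y)$ therefore yields
\begin{equation}\label{e:inv}
f(y)=\frac{K(a)e^{-a^\T y}}{(2\pi)^d}\int A(\omega)\exp\big(\ri\vartheta(\omega)+\ri\omega^\T(F(a)-y)\big)d\omega,
\end{equation}
where
\begin{align*}
A(\omega)&=e^{-|\omega|^2/2}\prod_r\big(1+(\omega^\T z_r(a))^2\big)^{1/2},\\
\vartheta(\omega)&=\sum_r\big(\arctan(\omega^\T z_r(a))-\omega^\T z_r(a)\big).
\end{align*}
By \eqref{e:za} and $|\arctan x-x|\le|x|^3/3$,
\[
e^{-|\omega|^2/2}\le A(\omega)\le e^{-\delta|\omega|^2/4},\qquad|\vartheta(\omega)|\le\eta|\omega|^3 .
\]
At $y=F(a)$ the integral in \eqref{e:inv}, which is real, equals
\[
\int A\cos\vartheta\ge\int A-\frac12\int A\vartheta^2\ge(2\pi)^{d/2}-C_d\eta^2\delta^{-3-d/2}.
\]
This is positive if $c_d$ is small. Hence $f(F(a))>0$ for all $|a|\le a_0$.

Put $y_0=F(0)=\sum_rz_r$ and $x=\delta a_0/2=\delta^2/(8\eta)$. We may assume that $x\ge1$. By \eqref{e:za}, the Hessian of $\log K$, which is $I-\sum_rz_r(a)z_r(a)^\T$, is at least $(\delta/2)I$. If $|y-y_0|<x$ and $|a|=a_0$, it follows that
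\[
a^\T(F(a)-y)\ge\delta a_0^2/2-a_0|y-y_0|>0 .
\]
So the minimum of $\log K(a)-a^\T y$ over $|a|\le a_0$ is attained at an interior point, where $F(a)=y$. Thus $f(y)>0$ whenever $|y-y_0|<x$.

For $|y-y_0|\ge x$ we use \eqref{e:inv} with $a=x(y-y_0)/|y-y_0|$. Since $K(a)\le\exp(|a|^2/2+a^\T y_0)$, we get
\[
|f(y)|\le C_d\delta^{-d/2}\exp\big(x^2/2-x|y-y_0|\big).
\]
The integral of the right side over $|y-y_0|\ge x$ is at most $C_d\delta^{-d/2}e^{-x^2/4}$.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{th-ker}.}
Let $\Pi_t$, $0\le t\le1$, be a Poisson process with rate $\lambda$, independent of the $z_r$, with $\Pi_1=\Pi$. Define the random functions
\[
f_t(y)=f\big(y-(1-t)\lambda\bar z;\,z_1,\ldots,z_{\Pi_t}\big).
\]
Their Fourier transforms are
\[
\hat f_t(\omega)=\exp\big(-|\omega|^2/2+\ri(1-t)\lambda\omega^\T\bar z\big)\prod_{r\le\Pi_t}(1+\ri\omega^\T z_r).
\]
For $s<t$, given the process up to time $s$, the product over $\Pi_s<r\le\Pi_t$ has expectation
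\[
E(1+\ri\omega^\T\bar z)^{\Pi_t-\Pi_s}=\exp\big(\ri(t-s)\lambda\omega^\T\bar z\big).
\]
Hence $\hat f_t(\omega)$ is a right continuous martingale for each $\omega$.

Let $t^*$ be the first $t$ at which $\|\sum_{r\le\Pi_t}z_rz_r^\T\|>1-\delta$, and $t^*=1$ if there is none. At time $t^*$ this norm is at most $1-\delta+\eta^2\le1-\delta/2$, so $|\hat f_{t^*}(\omega)|\le e^{-\delta|\omega|^2/4}$. Optional stopping, Fourier inversion and Fubini's theorem give
\[
Ef_{t^*}(y)=f_0(y)=\varphi(y-\lambda\bar z).
\]
Since $\int f_{t^*}=1$, the $L^1$ distance between $f_{t^*}$ and $f_{t^*}^+/\int f_{t^*}^+$ is at most $2\int f_{t^*}^-$. A draw $\tau^*$ from the latter density therefore satisfies
\[
\dtv\big(\tau^*,\cN(\lambda\bar z,I)\big)\le E\int f_{t^*}^- .
\]
The right side is bounded by Lemma~\ref{lem-pos}, with $\delta/2$ in place of $\delta$. Finally, we can take $\tau^*=\tau$ on the event $\|\sum_{r\le\Pi}z_rz_r^\T\|\le1-\delta$. \qed

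\subsection{Proofs of the results of Section~\ref{s:alr}}~\\

We first split a partial sum into a part with light tails and a small part with heavy tails. The dyadic decomposition is the one used to prove Nagaev type inequalities, cf.\ Liu et al.\ (2013).

\begin{lemma}\label{lem-mom}
Let Assumption~\ref{as-1} or Assumption~\ref{as-2} hold.\\
(i) For any set $A$ of indices, $\|\sum_{i\in A}u_i\|_2\le CM|A|^{1/2}$, where $C$ does not depend on $M$.\\
(ii) If $I$ is an interval of $b\ge2$ indices, then $b^{-1/2}\sum_{i\in I}u_i=L+H$, where $\|L\|_s\le Cs^2$ for all $s\ge2$. Under Assumption~\ref{as-1},
\[
\|H\|_p\le C\big(b^{1/p-1/2}+b^{1/2-\nu}\big)\log b,
\]
and under Assumption~\ref{as-2}, $H=0$.
\end{lemma}

\begin{proof}
It is enough to take $d=1$. For independent centered $y_r$ and $s\ge2$, we use the Marcinkiewicz--Zygmund, Bernstein and Rosenthal inequalities in the forms
\begin{align}
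\|\textstyle\sum y_r\|_s&\le Cs^{1/2}\big(\textstyle\sum\|y_r\|_s^2\big)^{1/2},\label{e:mz}\\
\|\textstyle\sum y_r\|_s&\le Cs\big[(\textstyle\sum Ey_r^2)^{1/2}+\max\|y_r\|_\infty\big],\label{e:be}\\
\|\textstyle\sum y_r\|_p&\le C_p\big[(\textstyle\sum Ey_r^2)^{1/2}+(\textstyle\sum E|y_r|^p)^{1/p}\big].\label{e:ro}
\end{align}
Write $u_i=\sum_{k\ge0}u_{i,k}$, where $u_{i,0}=E(u_i|\cF_{i,1})$ and
\[
u_{i,k}=E(u_i|\cF_{i,2^k})-E(u_i|\cF_{i,2^{k-1}}),\quad k\ge1.
\]
For fixed $k$ these variables are centered, and they are independent when $i$ runs through a residue class modulo $2^{k+2}$. Applying \eqref{e:mz} in each class and the Cauchy--Schwarz inequality over the classes, we get
\begin{equation}\label{e:cl}
\Big\|\sum_{i\in A}u_i\Big\|_s\le C(s|A|)^{1/2}\sum_{k\ge0}2^{k/2}\max_i\|u_{i,k}\|_s .
\end{equation}
With $s=2$ this proves (i).

Under Assumption~\ref{as-2}, the inequality $E|y|^s\le\|y\|_2\|y\|_{2s-2}^{s-1}$ gives $\|u_{i,k}\|_s\le Cs\rho^{2^{k-1}/s}$. Since $\sum_k2^{k/2}\rho^{2^{k-1}/s}\le Cs^{1/2}$, part (ii) follows from \eqref{e:cl}.

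Under Assumption~\ref{as-1}, we have $\|u_{i,k}\|_p\le M_k=C2^{-k\nu}$. If $2^k\le b$, each class has at most $n_k=2b/2^k$ elements in $I$. Put $x_k=n_k^{1/p}M_k$. Write $u_{i,k}=u'_{i,k}+u''_{i,k}$, where the two terms are the centered versions of $u_{i,k}{\bf 1}\{|u_{i,k}|\le x_k\}$ and $u_{i,k}{\bf 1}\{|u_{i,k}|>x_k\}$.

By \eqref{e:be}, the sum of the $u'_{i,k}$ over a class has $L^s$ norm at most $Csn_k^{1/2}M_k$. Next, $n_kE(u''_{i,k})^2\le n_kM_k^px_k^{2-p}=x_k^2$. So by \eqref{e:ro}, the sum of the $u''_{i,k}$ over a class has $L^p$ norm at most $Cx_k$. Adding over the classes, we obtain
\begin{align*}
\Big\|\sum_{i\in I}u'_{i,k}\Big\|_s&\le Csb^{1/2}2^{k(1/2-\nu)},\\
\Big\|\sum_{i\in I}u''_{i,k}\Big\|_p&\le Cb^{1/p}2^{k(1-1/p-\nu)}\le C(b^{1/p}+b^{1-\nu}).
\end{align*}
Let $b^{1/2}L$ be the sum of all $u'_{i,k}$ with $i\in I$ and $2^k\le b$, and let $b^{1/2}H$ be the rest. The terms with $2^k>b$ add at most $b\sum_{2^k>b}M_k\le Cb^{1-\nu}$ to $\|b^{1/2}H\|_p$. This proves (ii).
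\end{proof}

\noindent
{\it Proof of Theorem~\ref{th-main}.}
We treat cases (i) and (ii) together, with $N$ large. In both cases $n\le(\log N)^C$, $nb/\ell=1-O(\vare)$ and $g\ge\vare^{-2}$. Since $\vare\le1/\log N$, any probability bounded by $C\exp(-c\vare^{-2})$ is $O(N^{-2})$. We twice use the following fact. If $G$ is a standard normal vector of any dimension, independent of $(A,A')$, then
\begin{equation}\label{e:shift}
\dtv(A+\vare G,A'+\vare G)\le E|A-A'|/\vare .
\end{equation}
It follows by conditioning on $(A,A')$.

\smallskip
{\it Step 1: independent cells.}
Let $\zeta_r$ be the conditional expectation of $b^{-1/2}\sum_{i\in I_r}u_i$ given the $\xi_k$ with $k$ in the $r$th cell. The $\zeta_r$ of all cells in all blocks are independent and centered, and $\|\zeta_r\|_2\le C$ by Lemma~\ref{lem-mom}(i). Because of the margins of length $g$,
\begin{equation}\label{e:app}
\Big\|b^{-1/2}\sum_{i\in I_r}u_i-\zeta_r\Big\|_2\le b^{1/2}\varpi,
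\end{equation}
where $\varpi=Mg^{-\nu}$ in case (i) and $\varpi=M\rho^g$ in case (ii).

In block $j$ put $\theta=b^{1/2}\bar\mu_j$ and $U_r^*=\theta+\zeta_r+\vare G_r$. The Cauchy--Schwarz inequality gives
\[
\sum_{j,r}b^{-1}\Big|\sum_{i\in I_r}(\mu_i-\bar\mu_j)\Big|^2\le\Delta^2(\mu).
\]
By \eqref{e:shift} and \eqref{e:app}, the arrays $(U_r)$ and $(U_r^*)$, taken over all blocks, are within total variation distance $(\Delta(\mu)+N^{1/2}\varpi)/\vare$. The term $N^{1/2}\varpi/\vare$ is at most $(\log N)^C(N\ell^{-2\nu})^{1/2}$ in case (i) and $C/N$ in case (ii). The output depends on the data only through the $U_r$, so from now on we apply the transformation to the $U_r^*$.

Let $\Omega=n^{-1}\sum_{r\le n}E\zeta_r\zeta_r^\T$, so that $\|\Omega\|\le C$. By Lemma~\ref{lem-mom}(i) and \eqref{e:app},
\[
\Big\|\sum_{i\in B_j}u_i-b^{1/2}\sum_{r\le n}\zeta_r\Big\|_2\le C(\ell-nb)^{1/2}+\ell\varpi\le C(\vare\ell)^{1/2}.
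\]
In case (i) the last inequality uses $\nu>1/2$ and $\ell\ge N^{1/q}$. Consequently,
\begin{equation}\label{e:Om}
\|\Omega-\Sigma_j\|\le C\vare^{1/2}.
\end{equation}

\smallskip
{\it Step 2: the effect of truncation.}
Conditional expectations contract $L^s$ norms, so $\zeta_r=L+H$ with the bounds of Lemma~\ref{lem-mom}(ii). Fix a coordinate and, in that coordinate, put
\[
O=(|\zeta_r+\vare G_r|-R+2)^+\le(|L+\vare G_r|-R+3)^++(|H|-1)^+ .
\]
The moment bounds give $P\{|L+\vare G_r|>x\}\le C\exp(-cx^{1/2})$. Since $R\ge(\log N)^6$, the first term on the right has $L^2$ norm at most $N^{-3}$. Also $(|H|-1)^+\le\min(|H|,|H|^p)$. Hence $\|O\|_2\le\vare$ and $EO\le\beta\le\vare$, where $\beta=N^{-3}$ in case (ii) and
\[
\beta=N^{-3}+(\log N)^C\big(\ell^{1-p/2}+\ell^{p(1/2-\nu)}\big)
\]
in case (i).

For a fixed $y\in[-2,2]^d$ write $\Psi_r(y)=\psi(\zeta_r+\vare G_r+y)$. In each coordinate, truncation changes the argument by at most the corresponding $O$. Therefore
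\begin{equation}\label{e:bias}
\mbox{every coordinate of $E\Psi_r(y)-y$ lies in $[-\beta,\beta]$.}
\end{equation}
Likewise $\|\Psi_r(y)-\zeta_r\|_2\le|y|+C\vare$, and so
\begin{equation}\label{e:sec}
\|E\Psi_r(y)\Psi_r(y)^\T-E\zeta_r\zeta_r^\T\|\le C\vare\quad\mbox{for }|y|=O(\vare).
\end{equation}

\smallskip
{\it Step 3: center and scale.}
We show that in each block, with probability $1-O(N^{-2})$,
\begin{equation}\label{e:good}
|\hat c-\theta|\le\vare,\qquad n'\ge(1-2\vare)n,\qquad\|\widehat\Omega-\vare^{1/2}I-\Omega\|\le C\vare .
\end{equation}
By Chebyshev's inequality, a coordinate of a group average differs from that of $\theta$ by more than $\vare d^{-1/2}$ with probability at most $C/(k_0\vare^2)\le1/4$. By Hoeffding's inequality, the same happens to the median with probability at most $e^{-k_0/8}$. This gives the first bound.

Next, $k_0^2\le\vare n/2$, and the number of marks exceeds $3\vare n/2$ with probability at most $\exp(-\vare^2n/2)$. This gives the second bound.

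For the third, condition on $\hat c$ with $|\hat c-\theta|\le\vare$, and note that $\psi_r=\Psi_r(\theta-\hat c)$. By \eqref{e:sec} and $k_0^2\le\vare n/2$, the conditional mean of $\widehat\Omega-\vare^{1/2}I$ is within $C\vare$ of $\Omega$. Each entry is a sum of at most $n$ independent terms bounded by $R^2/(\vare n)$. It deviates from its mean by more than $\vare$ with probability at most
\[
2\exp\big(-\vare^4n/(2R^4)\big)\le2\exp(-\vare^{-2}/2).
\]

Let $\mathcal E$ be the event that \eqref{e:good} holds in all blocks, so that $P(\mathcal E^c)\le C/N$. Let $Q$ be the distribution of $V$ given $\mathcal E$. The variables $\hat c-\theta$ and $\psi_r$ do not depend on $\theta$, so $Q$ does not depend on $\mu$. By \eqref{e:out}, \eqref{e:Om} and \eqref{e:good}, $Q$ is concentrated on the set \eqref{e:V}.

\smallskip
{\it Step 4: removal of the bias.}
In all blocks, condition on $U_1^*,\ldots,U_{k_0^2}^*$, on the marks and on the marked $U_r^*$, and suppose that $\mathcal E$ occurs. Then $\hat c$, $\widehat\Omega$ and $V$ are fixed. The remaining $U_r^*$ are independent and keep their distributions.

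Each coordinate of $E\Psi_r(y)$ is a continuous function of the same coordinate of $y$. By \eqref{e:bias} and the intermediate value theorem, there are vectors $v_r\in[-\beta,\beta]^d$ such that
\[
E\Psi_r(\theta-\hat c+v_r)=\theta-\hat c .
\]
We replace each remaining $U_r^*$ by $U_r^*+v_r$. By \eqref{e:shift}, this changes the joint conditional distribution by at most $(dmn)^{1/2}\beta/\vare$. In case (ii) this is at most $C/N$. In case (i) it is at most
\[
\frac CN+(\log N)^C\big(N\ell^{1-p}+N\ell^{-1-p(2\nu-1)}\big)^{1/2}\le\frac CN+(\log N)^C\Big(\frac N{\ell^q}\Big)^{1/2},
\]
because $1+p(2\nu-1)\ge2\nu$.

\smallskip
{\it Step 5: the draw.}
After this replacement the blocks are still conditionally independent. In each of them $z_1,\ldots,z_{n'}$ are independent, with the common mean $\bar z=(\lambda\widehat\Omega)^{-1/2}(\theta-\hat c)$. Since $\widehat\Omega\ge\vare^{1/2}I$,
\[
|z_r|\le CRn^{-1/2}\vare^{-1/4}\le\eta:=\vare^{8d}.
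\]
Put $z_r=\bar z$ for $r>n'$. We apply Theorem~\ref{th-ker} with $\delta=\vare$, for which its exponential term is $O(N^{-2})$. By \eqref{e:good} and the Poisson tail bound, $P\{\Pi>n'\}\le\exp(-\vare^2n/2)$.

Write $\psi_r'=\Psi_r(\theta-\hat c+v_r)$. By \eqref{e:sec} and Hoeffding's inequality, with probability $1-O(N^{-2})$ the sum over the unmarked $r$ satisfies
\[
\frac1n\sum\psi_r'\psi_r'^\T\le\Omega+C\vare I .
\]
On the other hand, \eqref{e:good} and $\|\Omega\|\le C$ give
\[
(1-\vare)\frac\lambda n\widehat\Omega\ge(1-4\vare)\widehat\Omega\ge\Omega+(\vare^{1/2}-C\vare)I .
\]
As $\vare=o(\vare^{1/2})$, we get $\sum_{r\le n'}z_rz_r^\T\le(1-\vare)I$ with probability $1-O(N^{-2})$.

Theorem~\ref{th-ker} now shows that $\tau$ is within $O(N^{-2})$ of $\cN(\lambda\bar z,I)$. By \eqref{e:out}, $Y_j$ is then within $O(N^{-2})$ of
\[
\cN\big(b^{-1/2}\theta,\widehat\Omega/(\lambda b)\big)=\cN(\bar\mu_j,V_j/\ell).
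\]
We add these errors over the $m\le N$ blocks and integrate over the conditioning variables. Together with the errors of Steps 1, 3 and 4, this gives \eqref{e:main}. \qed

\medskip
\noindent
{\it Proof of Theorem~\ref{th-low}.}
Suppose first that $q=p-1$. Put
\[
x=8(C_0\ell)^{1/2},\qquad\pi_0=c_0\ell^{-p/2},\qquad w=\ell\pi_0,
\]
where the constant $c_0\le1/8$ is so small that $2x\pi_0^{1/p}\le M$. Then $w\le1/8$ and $mw^2=c_0^2N\ell^{1-p}\to\infty$.

Let the $\xi_i$ be independent Bernoulli variables with mean $\pi_0$. For signs $s_1,\ldots,s_m$ put $X_i=s_jx\xi_i$, $i\in B_j$. The errors are independent and satisfy Assumption~\ref{as-1}, and $\mu_i=s_jx\pi_0$ on $B_j$. Consider the event
\[
\mathcal A_s=\Big\{\sum_{j=1}^ms_j\,{\rm sign}(Y_j)>3mw\Big\}.
\]
Under any $\cG(\mu,Q)$ with $V_j\le C_0$, the summands are independent given $V$. Their means are at least $2\Phi(8w)-1\ge4w$, where $\Phi$ is the standard normal distribution function. By Chebyshev's inequality, $\mathcal A_s$ has probability at least $1-1/(mw^2)$.

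Now let $(Y,V)$ be the output of the transformation, and choose the signs independently and uniformly. Let $J$ be the set of blocks containing a nonzero observation. The mean and the variance of $|J|$ are at most $mw$, so $P\{|J|>2mw\}\le1/(mw)$. Given the data and $(Y,V)$, the signs $s_j$, $j\notin J$, are still independent and uniform. Hence
\[
P(\mathcal A_s)\le\frac1{mw}+\frac1{mw^2}\to0 .
\]
The same bound holds for some fixed choice of the signs. For that choice the total variation distance tends to one.

Suppose next that $q=2\nu$. Let $\delta^2=\ell^{-\nu-1/2}$, let $Z_i$ and $G_j$ be independent standard normal variables, and put
\[
X_i=c_1(Z_i+\delta G_j),\quad i\in B_j,\qquad\mbox{with }c_1=M/(2^{1/2}\|Z_1\|_p).
\]
These data have two descriptions. In the first, the means are $c_1\delta G_j$ and the errors are $c_1Z_i$. In the second, $\mu=0$ and $u_i=X_i$.

We check that the second description also satisfies Assumption~\ref{as-1}. Number the indices in a block from $1$ to $\ell$. A comparison of covariances shows that, with independent standard normal $\xi_k$, we can write
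\[
Z_i+\delta G_j=\Big(\frac{1+i\delta^2}{1+(i-1)\delta^2}\Big)^{1/2}\xi_i+\sum_{k<i}\frac{\delta^2\,\xi_k}{\big((1+(k-1)\delta^2)(1+k\delta^2)\big)^{1/2}} .
\]
So $u_i-E(u_i|\cF_{i,k})$ is normal with standard deviation at most $c_1\delta^2\ell^{1/2}=c_1\ell^{-\nu}$, and it vanishes for $k\ge\ell-1$. Also $\|u_i\|_p\le M$.

Put $y=c_1^2m\ell\delta^2/(2C_0)$. Then $y^2/m=cN\ell^{-2\nu}\to\infty$, and also $m\to\infty$. Let
\[
\mathcal A=\Big\{\sum_{j=1}^m\ell Y_j^2/V_j>m+y/2\Big\}.
\]
Under $\cG(0,Q)$ the sum is $\chi^2_m$, so $\mathcal A$ has probability at most $8m/y^2\to0$.

With probability tending to one, $\sum G_j^2\ge m/2$. For such means, under $\cG(\mu,Q)$ and given $V$, the sum is noncentral $\chi^2_m$ with noncentrality $y'\ge y$. Its mean is $m+y'$ and its variance is $2m+4y'$, so the probability of $\mathcal A$ tends to one, uniformly.

Let $d_N$ be the quantity $\sup\inf\dtv$ in the theorem. The second description gives $P(\mathcal A)\le d_N+o(1)$. The first, after conditioning on the $G_j$, gives $P(\mathcal A)\ge1-d_N-o(1)$. Hence $\liminf d_N\ge1/2$. \qed

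\medskip
\noindent
{\it Proof of Theorem~\ref{th-pow}.}
We first show that
\begin{equation}\label{e:lrv}
\max_{1\le j\le m}\Big|\Sigma_j-\frac{\sigma^2}\ell\sum_{i\in B_j}a^2(i/N)\Big|\to0 .
\end{equation}
A function of bounded variation is a uniform limit of step functions. By Lemma~\ref{lem-mom}(i), replacing $a$ with $a^*$ changes $\Sigma_j^{1/2}$ by at most $C\sup|a-a^*|$. So we may assume that $a$ is a step function. By stationarity, the sum of the $e_i$ over an interval $I$ with $|I|\le\ell$ has variance $\sigma^2|I|+o(\ell)$, uniformly in $I$. By polarization, the sums over two disjoint intervals in a block have covariance $o(\ell)$. This proves \eqref{e:lrv}.

(i) We have $\Delta^2(\mu)\le C\ell/N=o(\vare^2)$. By Theorem~\ref{th-main}, we may assume that $(Y,V)$ has distribution $\cG(\mu,Q)$. It is enough to prove the convergence conditionally, along an arbitrary sequence of values of $V$ satisfying \eqref{e:V}.

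By \eqref{e:lrv}, the functions $t\mapsto V_{\lceil mt\rceil}$ are bounded away from zero and infinity. They converge to $\sigma^2a^2(t)$ at the continuity points of $a$. Let $\Lambda_N$ be piecewise linear with $\Lambda_N(j/m)=t_j/T$. It follows that $T/N\to\mathcal J$, and that $\Lambda_N\to\Lambda$ and $\Lambda_N^{-1}\to\Lambda^{-1}$ uniformly.

By \eqref{e:wn}, $\widehat Z_N$ is distributed as $B+D_N$, where $D_N(0)=0$ and
\[
D_N'(x)=(T/N)^{1/2}\Big(h_N(x)-\int_0^1h_N(y)dy\Big).
\]
Here $h_N(x)$ is the average of $h(i/N)$ over the block with index $\lceil m\Lambda_N^{-1}(x)\rceil$. Now $h_N\to h\circ\Lambda^{-1}$ boundedly and almost everywhere, so $D_N'\to D'$ in $L^2[0,1]$. By the Cameron--Martin formula,
\[
\dtv(B+D_N,B+D)\le\|D_N'-D'\|_{L^2[0,1]}\to0 .
\]
The same calculation applies to the oracle process, for which \eqref{e:wn} holds exactly.

(ii) We apply Theorem~\ref{th-main} to the blocks on which $\mu$ is constant. There are fewer than $k_1$ other blocks. Since $V_j\ge\vare^{1/2}$ always, they add $o(N)$ to $T$. By \eqref{e:V} and \eqref{e:lrv}, with probability tending to one $cN\le T\le CN$, and the blocks lying inside the $k$th regime fill an interval of length at least $cN$ on the new time scale. On this interval $S$ is within $O_P(N^{1/2})$ of a linear function with slope $\mu_N^{(k)}$.

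Hence, on an interval of length at least $c$, $\widehat Z_N$ is within $O_P(1)$ of a linear function with slope $T^{1/2}(\mu_N^{(k)}-S(T)/T)$. For some $k$, this slope is at least $T^{1/2}\max_{k,k'}|\mu_N^{(k)}-\mu_N^{(k')}|/2$ in absolute value. This bound tends to infinity in probability, and the claim follows. \qed

\medskip
\noindent
{\it Proof of Theorem~\ref{th-or}.}
The risk $\cR_N(v)$ is nondecreasing in each $v_j$, because one can add independent normal noise. For each of the countably many $v$ with rational entries, fix a rule whose maximal risk is within $1/N$ of $\cR_N(v)$.

Given $(Y,V)$, let $V'$ be the first rational $v$, in a fixed enumeration, with $V_j\le v_j\le V_j+\vare I$ for all $j$. Add independent $\cN(0,(V_j'-V_j)/\ell)$ noise to $Y_j$, and let $\hat\delta_N$ be the result of applying the rule chosen for $V'$. Under $\cG(\mu,Q)$, its risk given $V$ is at most $\cR_N(V')+1/N$. By \eqref{e:V} and $\Sigma_j\ge cI$, we have $V_j'\le(1+C\vare^{1/2})\Sigma_j$. The first claim now follows from \eqref{e:main}.

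For the converse, replace $\mu_i$ with $\bar\mu_j$ on each $B_j$. This changes the distribution of the normal data by at most $c^{-1/2}\Delta(\mu)=o(1)$ in total variation. In the new model the block averages are sufficient, and they are independent $\cN(\bar\mu_j,\Sigma_j/\ell)$. So the maximal risk of any rule in that model is at least $\cR_N(\Sigma)$. \qed

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Beskos, A., Papaspiliopoulos, O., Roberts, G.O. and Fearnhead, P. (2006). Exact and computationally efficient likelihood--based estimation for discretely observed diffusion processes. {\it J. R. Stat. Soc. B} {\bf 68}.

Bonnerjee, S., Karmakar, S. and Wu, W.B. (2024). Gaussian approximation for non--stationary time series with optimal rate and explicit construction. arXiv:2408.02913.

Brown, L.D. and Low, M.G. (1996). Asymptotic equivalence of nonparametric regression and white noise. {\it Ann. Statist.} {\bf 24}.

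Cai, T.T. and Zhou, H.H. (2009). Asymptotic equivalence and adaptive estimation for robust nonparametric regression. {\it Ann. Statist.} {\bf 37}.

Carter, A.V. (2007). Asymptotic approximation of nonparametric regression experiments with unknown variances. {\it Ann. Statist.} {\bf 35}.

Cs\"org\H{o}, M. and Horv\'ath, L. (1997). {\it Limit Theorems in Change--Point Analysis.} Wiley.

D\"umbgen, L. and Spokoiny, V.G. (2001). Multiscale testing of qualitative hypotheses. {\it Ann. Statist.} {\bf 29}.

Frick, K., Munk, A. and Sieling, H. (2014). Multiscale change point inference. {\it J. R. Stat. Soc. B} {\bf 76}.

G\'orecki, T., Horv\'ath, L. and Kokoszka, P. (2018). Change point detection in heteroscedastic time series. {\it Econom. Stat.} {\bf 7}; arXiv:1612.02794.

Grama, I. and Nussbaum, M. (2002). Asymptotic equivalence for nonparametric regression. {\it Math. Methods Statist.} {\bf 11}.

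Heinrichs, F. and Mies, F. (2026). Self--normalised change point tests that remain pivotal under non--stationarity. arXiv:2610.39404.

Horv\'ath, L., Rice, G. and Zhao, Y. (2025). Detecting multiple change points in linear models with heteroscedasticity. arXiv:2505.01296.

Jewell, S., Fearnhead, P. and Witten, D. (2022). Testing for a change in mean after changepoint detection. {\it J. R. Stat. Soc. B} {\bf 84}.

K\"ohne, J. and Mies, F. (2025). At the edge of Donsker's theorem: asymptotics of multiscale scan statistics. arXiv:2506.05112.

Liu, W., Xiao, H. and Wu, W.B. (2013). Probability and moment inequalities under dependence. {\it Statist. Sinica} {\bf 23}.

Lou, M., Bresler, G. and Pananjady, A. (2024). Computationally efficient reductions between some statistical models. arXiv:2402.07717.

Mies, F. and Steland, A. (2023). Sequential Gaussian approximation for nonstationary time series in high dimensions. {\it Bernoulli} {\bf 29}.

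Stein, C. (1945). A two--sample test for a linear hypothesis whose power is independent of the variance. {\it Ann. Math. Statist.} {\bf 16}.

Verzelen, N., Fromont, M., Lerasle, M. and Reynaud--Bouret, P. (2023). Optimal change--point detection and localization. {\it Ann. Statist.} {\bf 51}.

Wagner, W. (1987). Unbiased Monte Carlo evaluation of certain functional integrals. {\it J. Comput. Phys.} {\bf 71}.

Xu, K.--L. and Phillips, P.C.B. (2008). Adaptive estimation of autoregressive models with time--varying variances. {\it J. Econometrics} {\bf 142}.

Zhou, Z. (2013). Heteroscedasticity and autocorrelation robust structural change detection. {\it J. Amer. Statist. Assoc.} {\bf 108}.
\par}

\end{document}
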